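\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[a4paper,left=2cm,right=2cm,top=2.5cm,bottom=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem,hyperref}
\setlist[enumerate]{label={\rm(\roman*)},leftmargin=2em}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\nrm{\lVert}{\rVert}
\DeclarePairedDelimiter\av{\langle}{\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathcal I}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\TT}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\makeatletter
\def\paragraph{\medskip\@startsection{paragraph}{4}%
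  \z@\z@{-\fontdimen2\font}{\normalfont\bfseries}}
\makeatother

\title{Optimality problems for maximal Fourier sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Fourier series is controlled by the maximal function of its partial sums.
We ask how much integrability of the data is needed for this maximal function to be integrable.
Since the work of Hunt, the answer has been known to lie between $L\log L$ and $L(\log L)^2$.
We prove that the critical exponent for the trigonometric system is~$1$.
The Carleson operator maps $L(\log L)^\alpha$ into $L^1$ for every $\alpha>1$, and its norm on $L^p$ is $(p-1)^{-1+o(1)}$ as $p\to1$.
For the Walsh system, we solve the problem completely and the answer is different.
The largest Orlicz domain, and even the largest rearrangement-invariant one, is $L(\log L)^{3/2}$, and the norm on $L^p$ has exact order $(p-1)^{-3/2}$.
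\end{abstract}

\maketitle

\section{Introduction}

Once an operator is known to be bounded, one wants to know the weakest assumption on the data under which the conclusion survives.
Given an operator $T$ and a target space $Y$, this amounts to finding the largest space $X$ in
\begin{equation*}
	T\colon X\to Y.
\end{equation*}
Near an endpoint, Lebesgue spaces are usually too coarse for this purpose, and one turns to Orlicz spaces or to general rearrangement-invariant (r.i.) Banach function spaces.
The principal alternative of Musil, Pick and Tak\'a\v c~\cite{MPT} links the two classes: if $X$ is the largest r.i.\ domain, then the only candidate for the largest Orlicz domain is the Orlicz space with the same fundamental function as~$X$.
To use it, one has to know this fundamental function.
For the maximal operator and the Laplace transform, it comes from a rearrangement inequality.
Oscillatory operators are harder, and the Fourier transform is singled out in~\cite{MPT} as a case in which the r.i.\ information was missing.

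We study the problem for the operator that governs pointwise Fourier inversion.
Let $S_nf=\sum_{\abs m\le n}\hat f(m)e^{2\pi imx}$, and let $W_nf$ be the sum of the first $n$ terms of the Walsh--Paley series of $f$ on $[0,1)$.
The \emph{Carleson operator} and the \emph{Walsh--Carleson operator} are
\begin{equation*}
	S^*f=\sup_n\abs{S_nf}
	\quad\text{and}\quad
	W^*f=\sup_n\abs{W_nf}.
\end{equation*}
Both are bounded on $L^p$ for $1<p<\infty$, by the theorems of Carleson~\cite{Car}, Hunt~\cite{Hun}, Billard~\cite{Bil} and Sj\"olin~\cite{Sjo}.
The estimates of Hunt and Sj\"olin also show that both map $L(\log L)^2$ into $L^1$, and they lead to the bound $C(p-1)^{-2}$ for the norms on $L^p$ as $p\to1$.
On the other hand, comparison with the Hardy--Littlewood maximal operator shows that the exponent $2$ cannot be lowered below~$1$.
To our knowledge, neither of these two exponents has been improved since.

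\subsection{The Trigonometric System}

Our main result determines the exponent.

\begin{mainthm}[the sharp exponent in the Carleson--Hunt theorem]\label{T:trig}
There is an absolute constant $C$ such that
\begin{equation}\label{E:trig-orlicz}
	\int_0^1S^*f\le C+C\int_0^1\abs f\log(e+\abs f)\exp\Bigl(C\sqrt{\log\log(e+\abs f)}\Bigr)
\end{equation}
for every $f\in L^1$, and
\begin{equation}\label{E:trig-Lp}
	\frac1{C(p-1)}\le\nrm{S^*}_{L^p\to L^p}\le\frac C{p-1}\exp\Bigl(C\sqrt{\log\tfrac1{p-1}}\Bigr)
	\quad\text{for $p\in(1,2]$.}
\end{equation}
In particular, $S^*\colon L(\log L)^\alpha\to L^1$ holds for every $\alpha>1$ and for no $\alpha\in[0,1)$.
\end{mainthm}

The lower bounds are classical, and the upper bounds are new.
We do not decide the case $\alpha=1$, that is, whether the factor $\exp(C\sqrt{\,\cdot\,})$ can be removed.

\subsection{The Walsh System}

The Walsh system is the standard model for the trigonometric one.
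In the present problem, the model gives a different answer, which we find exactly.

\begin{mainthm}[the optimal domain for the Walsh--Carleson operator]\label{T:walsh}
An r.i.\ space $X$ over $[0,1)$ satisfies $W^*\colon X\to L^1$ if and only if $X\subset L(\log L)^{3/2}$.
Thus $L(\log L)^{3/2}$ is both the largest r.i.\ domain and the largest Orlicz domain.
Moreover,
\begin{equation*}
	\nrm{W^*}_{L^p\to L^p}\approx(p-1)^{-3/2}\quad\text{for $p\in(1,2]$.}
\end{equation*}
\end{mainthm}

\subsection{The Method}

For an integer $D\ge4$, we say that $f$ has \emph{height $D$} if $\nrm f_1\le1$ and $\abs f\le2^D$.
Both theorems reduce to estimates for such functions.
The classical bound $D^2$ is a product of two costs.
There are $D$ Calder\'on--Zygmund levels, and each of them costs the logarithm of the number of relevant frequencies, which is again about~$D$.

To avoid multiplying these costs, we pass to the adjoint operator and measure a function on an interval by a Marcinkiewicz norm of its local Fourier coefficients.
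The key fact is Theorem~\ref{T:multiplier}.
It says that multiplication by any block of scales of the adjoint sum takes the norm at the fine end of the block to the norm at the coarse end, with a loss of only a power of $\log D$.
This can be iterated, so products of many blocks have small integrals.
A counting argument then gives almost exponential integrability of the adjoint.
For the Walsh system, we use instead an entropy estimate for a modulated square function.

\subsection{Related work}

Most work near $L^1$ concerns almost everywhere convergence, which corresponds to the larger target~$L^{1,\infty}$.
Antonov~\cite{Ant} proved convergence in $L\log L\log\log\log L$, and a recent preprint of OpenAI~\cite{OAI} asserts it in $L\log L$.
Konyagin~\cite{Kon} proved divergence in $L(\log L)^\alpha$ for $\alpha<1/2$; see also the recent paper of Gabdullin~\cite{Gab}.
Di Plinio and Fragkos~\cite{DF} showed that the \emph{weak} $L^p$ norm of the Carleson operator is $O((p-1)^{-1})$.
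Passing from such weak-type bounds to strong ones by interpolation costs one more logarithm and returns the exponent~$2$.
We use none of these results.
For lacunary partial sums, Lie~\cite{Lie} proved the sharp bound from $L\log L$ to $L^1$.
Optimal r.i.\ inequalities for the Fourier transform itself were obtained by Saucedo and Tikhonov~\cite{ST}.
The exponent $3/2$ occurs also in Bourgain's sharp bound for the Littlewood--Paley square function~\cite{Bou}.

Several of our tools are borrowed.
Section~\ref{S:shifts} adapts the selection of frequencies by thresholds from \cite{Car,Bil,Hun,Sjo}, with an almost orthogonality argument in the spirit of Lacey and Thiele~\cite{LT}.
Counting jumps in the frequency variable is suggested by the variation-norm theorem of Oberlin, Seeger, Tao, Thiele and Wright~\cite{OSTTW}.
We use Petermichl's representation of the Hilbert kernel~\cite{Pet}.
Lemma~\ref{L:entropy} is a relative of Chang's lemma~\cite{Cha} and of its entropy proof by Impagliazzo, Moore and Russell~\cite{IMR}.
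Lemma~\ref{L:extrapolation} is a version of Tao's converse extrapolation theorem~\cite{Tao}.

\subsection{How to Read the Paper}

Section~\ref{S:shifts} contains the time-frequency analysis that we need, and Section~\ref{S:multiplier} proves the multiplier theorem.
Section~\ref{S:trig} applies it to $S^*$.
Section~\ref{S:walsh} treats $W^*$ and depends only on Lemma~\ref{L:jumps}.
The main theorems are deduced in Section~\ref{S:optimal}.
Notation is introduced where it is first used.
The constants in $\lesssim$, $\approx$ and $O(\cdot)$ are absolute, except in Lemma~\ref{L:extrapolation}.

\section{Modulated Haar Shifts}\label{S:shifts}

In this section, we show that a modulated Haar shift contributes little until its frequency comes close to a member of a short list.

\paragraph{Haar shifts}

We write $e_\xi(y)=e^{2\pi i\xi y}$, $\av g_Q=\abs Q^{-1}\int_Qg$ and $\nrm g_{2,Q}=\av{\abs g^2}_Q^{1/2}$.
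Dyadic intervals are understood to lie in $[0,1)$.
If $Q_-$ and $Q_+$ are the left and right children of $Q$, we set $h_Q=\chi_{Q_-}-\chi_{Q_+}$, $k_Q=h_{Q_-}-h_{Q_+}$ and
\begin{equation*}
	T_Q^\xi g(x)=e_{-\xi}(x)\av{ge_\xi h_Q}_Q\,k_Q(x)\quad\text{for $\xi\in\R$.}
\end{equation*}
A \emph{chain at $x$} is a finite set of dyadic intervals of consecutive generations, all containing~$x$.
Our statements are invariant under affine changes of variable, so in proofs we may rescale a dyadic interval $J$ to $[0,1)$.

\begin{lemma}\label{L:jumps}
Let $J$ be dyadic, $g\in L^1(J)$, $\lambda>0$ and $\abs{\varepsilon_Q}\le1$.
There is a function $V\colon J\to\{1,2,\dots\}$, with $\abs{\{V>k\}}\le2^{-k}\abs J$ for all integers $k\ge0$, having the following property.
Suppose that $x\in I\subset J$, where $I$ is dyadic, and that $\abs{\av g_Q}\le\lambda$ for all dyadic $Q$ with $I\subset Q\subset J$.
Then the chain $\{Q:I\subsetneq Q\subset J\}$ splits into at most $V(x)$ chains such that
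\begin{equation*}
	\abs[\Big]{\sum_{Q\in\CC}\varepsilon_Q\av{gh_Q}_Qk_Q(x)}\le16\lambda
\end{equation*}
for every subchain $\CC$ of any one of them.
The same holds with $h_Q(x)$ in place of $k_Q(x)$.
\end{lemma}

\begin{proof}
Let $\GG$ consist of those $Q\subset J$ for which the average of $g$ has modulus at most $\lambda$ on $Q$, on all its ancestors in $J$, and on at least one of its children.
It contains the chain in question, and $\abs{\av{gh_Q}_Q}\le2\lambda$ for $Q\in\GG$.
If $\GG$ is nonempty, the stopped martingale $\av g_J+\sum_{Q\in\GG}\av{gh_Q}_Qh_Q$ is bounded by $3\lambda$.
Hence
\begin{equation*}
	\sum_{Q\in\GG,\,Q\subset P}\abs{\av{gh_Q}_Q}^2\abs Q\le9\lambda^2\abs P\quad\text{for every dyadic $P\subset J$.}
\end{equation*}
Thus $\sum_{Q\in\GG}\varepsilon_Q\av{gh_Q}_Qk_Q$, summed by generations, is a martingale with increments at most $2\lambda$, and its remaining conditional variance never exceeds $9\lambda^2+4\lambda^2$.
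By Kolmogorov's inequality, after any stopping time it moves by more than $6\lambda$ with conditional probability at most $1/2$.
Let $V-1$ be the number of such successive moves, and cut the chain after each of them.
The proof for $h_Q$ is the same.
\end{proof}

If finitely many such functions $V_t$ are given on intervals $Q_t\subset J$ and extended by zero, then the union bound gives
\begin{equation}\label{E:union}
	\av{\max_tV_t}_J\lesssim\log\Bigl(2+\frac1{\abs J}\sum_t\abs{Q_t}\Bigr).
\end{equation}

\paragraph{Admissible functions}

By a \emph{partition} $\II$ of $J$, we mean a finite partition into dyadic intervals.
We denote by $\QQ(\II)$ the family of dyadic $Q\subset J$ which strictly contain a member of~$\II$.
For $N\ge16$, a function $g$ on $J$ is \emph{$(\II,N)$-admissible} if
\begin{equation*}
	\sup_{\xi\in\R}\abs{\av{ge_\xi}_I}\le1
	\quad\text{and}\quad
	\nrm g_{2,I}^2\le N\quad\text{for every $I\in\II$.}
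\end{equation*}
These bounds pass to unions of members of $\II$.
For $Q\in\QQ(\II)$, the function $\xi\mapsto T^\xi_Qg(x)$ is then bounded by $1$ and has exponential type at most $2\pi\abs Q$.
Bernstein's inequality therefore gives
\begin{equation}\label{E:bernstein}
	\sum_{Q\in\CC}\abs{T_Q^\xi g(x)-T_Q^\eta g(x)}\le4\pi\abs P\abs{\xi-\eta}
\end{equation}
for every chain $\CC\subset\QQ(\II)$ at $x$ with largest member $P$.

\paragraph{Tops}

A \emph{top} is a pair $t=(Q_t,\xi_t)$ of a dyadic interval and a real number.
The \emph{counting function} of a finite family $\TT$ of tops is $\sum_{t\in\TT}\chi_{Q_t}$.
We also set
\begin{equation}\label{E:rho}
	\varrho_\TT(x,\xi)=\min\bigl\{\abs{Q_t}^{-1}+\abs{\xi-\xi_t}:t\in\TT,\ x\in Q_t\bigr\}.
\end{equation}
It will be essential that the bound for the counting function in the next lemma is linear in~$N$.

\begin{lemma}\label{L:tops}
Let $g$ be $(\II,N)$-admissible on $J$ and $\lambda\in(0,1]$.
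There is a finite family $\TT_\lambda$ of tops, with intervals in $\II\cup\QQ(\II)$, whose counting function $\nu_\lambda$ obeys $\av{\nu_\lambda}_J\lesssim N\lambda^{-4}$ and which has the following property.
If $x\in Q\in\II\cup\QQ(\II)$ and $\abs{\av{ge_\xi}_Q}>\lambda$, then some $t\in\TT_\lambda$ satisfies $Q\subset Q_t$ and
\begin{equation*}
	\abs Q\abs{\xi-\xi_t}\le R_\lambda(x)=C\lambda^{-2}\log^2\frac{2+\nu_\lambda(x)}\lambda,
\end{equation*}
where $C\ge4$ is absolute.
\end{lemma}

\begin{proof}
Let $J=[0,1)$ and $\delta=c\lambda^2$, where $c>0$ is small.
Call $\xi$ \emph{large for $Q$} if $\abs{\av{ge_\xi}_Q}>\lambda$.

First consider those $Q$ that contain some $I\in\II$ with $\abs I>\delta\abs Q$.
Their total length is at most $2/\delta$.
For each of them, choose a maximal $\abs Q^{-1}$-separated set of large frequencies $\xi$, and put the pairs $(Q,\xi)$ into $\TT_\lambda$.
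Separated frequencies satisfy the Bessel inequality $\sum_\xi\abs{\av{ge_\xi}_Q}^2\lesssim\nrm g_{2,Q}^2$, so these tops have total length $O(N\lambda^{-4})$.

For the remaining intervals, we use smooth cut-offs.
Fix $\psi\ge0$, supported in $[-1,1]$, with $\int\psi=1$ and $\abs{\hat\psi(\xi)}\lesssim e^{-\sqrt{\abs\xi}}$.
Set $\varphi=\chi_{[\delta,1-\delta]}*\delta^{-1}\psi(\cdot/\delta)$, and let $\varphi_Q$ be its affine copy on $Q$.
By the Cauchy--Schwarz inequality and Plancherel's theorem, $\nrm{\hat\varphi_Q}_1=\nrm{\hat\varphi}_1\lesssim\delta^{-1/2}$.
Fourier inversion then gives $\abs{\av{ge_\xi(1-\varphi_Q)}_I}\lesssim\delta^{-1/2}$ for $I\in\II$.
The members of $\II$ inside $Q$ on which $\varphi_Q$ is not identically $1$ have total length at most $6\delta\abs Q$.
Consequently, if $c$ is small enough,
\begin{equation}\label{E:smooth-large}
	\abs{\av{ge_\xi\varphi_Q}_Q}\ge\lambda/2\quad\text{whenever $\xi$ is large for $Q$.}
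\end{equation}
Moreover, for $Q\subset P$ and $\zeta\in\R$,
\begin{equation}\label{E:gram}
	\abs[\Big]{\int\varphi_P\varphi_Qe_\zeta}
	\lesssim\abs P\abs Q\int_\R e^{-\sqrt{\delta\abs P\abs\eta}-\sqrt{\delta\abs Q\abs{\zeta-\eta}}}\dd\eta
	\lesssim\frac{\abs Q}\delta e^{-\frac12\sqrt{\delta\abs Q\abs\zeta}}.
\end{equation}
Choose $r_j=C'\delta^{-1}\log^2((2+j)/\delta)$, with $C'$ so large that the left-hand side of \eqref{E:gram} is at most $\abs Q/(j+1)$ when $\abs Q\abs\zeta>r_j$.

We now make a second, separate selection, going through the remaining intervals in order of decreasing length.
Suppose that we are at $Q$ and that $j$ tops with $Q_t\supset Q$ have been selected so far.
If some large $\xi$ satisfies $\abs Q\abs{\xi-\xi_t}>r_j$ for all of them, select $(Q,\xi)$ and repeat.
Let $\Sigma$ be the total length selected at any stage.
By the choice of $r_j$, one has $\nrm{\sum_tz_te_{\xi_t}\varphi_{Q_t}}_2^2\le3\Sigma$ for all unimodular numbers $z_t$.
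Together with \eqref{E:smooth-large}, this gives $\lambda\Sigma/2\le\sqrt{3N\Sigma}$, that is, $\Sigma\le12N\lambda^{-2}$.
Hence the process terminates.
We add the selected tops to $\TT_\lambda$, and the required property follows from the stopping rule.
\end{proof}

\begin{proposition}[the sum before a top is reached]\label{P:structure}
Let $g$ be $(\II,N)$-admissible on $J$.
There are a finite family $\TT\ni(J,0)$ of tops, with intervals in $\II\cup\QQ(\II)$, and a function $H\ge1$ on $J$ such that
\begin{equation*}
	\sum_{t\in\TT}\abs{Q_t}\lesssim\abs J\,N\log^4N,\qquad\av H_J\lesssim\log\log N,
\end{equation*}
and $\abs{\sum_{Q\in\CC}T_Q^\xi g(x)}\le H(x)$ whenever $\xi\in\R$ and $\CC\subset\QQ(\II)$ is a chain at $x$ whose members all satisfy $\abs Q\varrho_\TT(x,\xi)>1$.
\end{proposition}

\begin{proof}
Let $\lambda$ range over the powers of $2$ in $(0,1]$, and fix one of them, $\lambda_0\approx1/\log N$.
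Set $\TT=\TT_{\lambda_0}\cup\{(J,0)\}$ and $l_\lambda=\lceil\log_2(4R_\lambda/\lambda)\rceil$.
For $t\in\TT_\lambda$, let $V_{\lambda,t}$ be given by Lemma~\ref{L:jumps} for $ge_{\xi_t}$ on $Q_t$ at the level $2\lambda$.

Fix $x$, $\xi$ and $\CC$.
Let $J=Q_0\supset Q_1\supset\dots\supset Q_m\in\II$ be the dyadic intervals containing $x$, and define the non-decreasing sequence
\begin{equation*}
	s_i=\sup\bigl\{\abs{\av{ge_\eta}_{Q_j}}:j\le i,\ \abs{Q_i}\abs{\eta-\xi}\le1\bigr\}.
\end{equation*}
Note that $\abs{T_{Q_i}^\xi g(x)}\le\min\{1,2s_{i+1}\}$.
If $s_i>\lambda$, then Lemma~\ref{L:tops} provides $t\in\TT_\lambda$ with $Q_i\subset Q_t$ and $\abs{Q_i}\abs{\xi-\xi_t}\le2R_\lambda(x)$.
Therefore
\begin{equation}\label{E:close}
	\abs{Q_j}\abs{\xi-\xi_t}\le\lambda/2
	\quad\text{and}\quad
	\abs{Q_j}\le\abs{Q_t}/2\quad\text{for $j\ge i+l_\lambda(x)$.}
\end{equation}
For $\lambda=\lambda_0$, this shows that at most $l_{\lambda_0}(x)+1$ members $Q_i$ of $\CC$ have $s_{i+1}>\lambda_0$.

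Now let $\lambda<\lambda_0$.
The members $Q_i$ of $\CC$ with $\lambda<s_{i+1}\le2\lambda$ form a chain.
Its first $l_\lambda(x)+1$ members contribute at most $4\lambda$ each.
In the others, \eqref{E:close} and \eqref{E:bernstein} allow us to replace $\xi$ by a single $\xi_t$, $t\in\TT_\lambda$, at total cost $2\pi\lambda$.
If $Q_i$ is the last of them, then $\abs{\av{ge_{\xi_t}}_{Q_j}}\le s_{i+1}\le2\lambda$ for all $j\le i+1$.
So Lemma~\ref{L:jumps} bounds the resulting sum by $32\lambda V_{\lambda,t}(x)$.
Terms with $s_{i+1}=0$ vanish.
We may thus take
\begin{equation*}
	H=Cl_{\lambda_0}+C\sum_{\lambda<\lambda_0}\lambda\Bigl(l_\lambda+\max_{t\in\TT_\lambda}V_{\lambda,t}\Bigr).
\end{equation*}
By Jensen's inequality, $\av{l_\lambda}_J\lesssim\log(1/\lambda)+\log\log N$.
By \eqref{E:union}, $\av{\max_tV_{\lambda,t}}_J\lesssim\log(N/\lambda)$.
The bound for $\av H_J$ follows from the choice of $\lambda_0$.
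\end{proof}

\section{A Multiplier Theorem for Local Marcinkiewicz Norms}\label{S:multiplier}

\paragraph{Adjoint sums}

Fix a measurable function $a$ with $\abs a\le1$, a frequency $\xi(x)\in\R$ and a dyadic interval $P(x)\ni x$, the last two being measurable in $x$ and taking finitely many values.
Define
\begin{equation}\label{E:GQ}
	G_Q(y)=\frac{h_Q(y)}{\abs Q}\int_{\{x\in Q:\,Q\subset P(x)\}}a(x)k_Q(x)e_{\xi(x)}(y-x)\dd x,
\end{equation}
so that
\begin{equation*}
	\int gG_Q=\int_{\{x\in Q:\,Q\subset P(x)\}}a(x)T_Q^{\xi(x)}g(x)\dd x.
\end{equation*}
For a partition $\II$ of $J$, we write $G_\II=\sum_{Q\in\QQ(\II)}G_Q$.
On each member of $\II$, this function is an \emph{exponential sum}, that is, a finite linear combination of the functions $e_\xi$.

Pairing $G_\II$ with an admissible function costs $\log N$.
The next proposition shows that this cost nearly disappears when it is shared among about $N$ frequencies.

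\begin{proposition}\label{P:flat}
Let $g$ be $(\II,N)$-admissible on $[0,1)$.
Let $u=\sum_{m\in\mathbb Z}u_me_m$ have at most $n$ nonzero coefficients, all of modulus at most $1$.
Then
\begin{equation*}
	\abs[\Big]{\int_0^1ugG_\II}\lesssim n\log(2+N/n)+n\log\log(nN).
\end{equation*}
\end{proposition}

\begin{proof}
Let $F_x(\xi)$ be the sum of $T_Q^\xi g(x)$ over all $Q\in\QQ(\II)$ with $x\in Q\subset P(x)$.
Then
\begin{equation}\label{E:shift-identity}
	\int_0^1ugG_\II=\int_0^1a(x)\sum_mu_me_m(x)F_x\bigl(\xi(x)+m\bigr)\dd x.
\end{equation}
Take $\TT$ and $H$ from Proposition~\ref{P:structure}.
For $t\in\TT$, let $V_t$ be given by Lemma~\ref{L:jumps} for $ge_{\xi_t}$ on $Q_t$ at the level~$1$.

Fix $x$ and an ordering of $\TT$, and assign each $\xi\in\R$ to the first top that attains the minimum in \eqref{E:rho}.
Since $\abs{\xi-\xi_t}-\abs{\xi-\xi_{t'}}$ is monotone in $\xi$, the set assigned to $t$ is an interval, which we call its cell.
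For $\xi$ in this cell, Proposition~\ref{P:structure} and \eqref{E:bernstein} give
\begin{equation*}
	F_x(\xi)=O\bigl(H(x)\bigr)+\sum_{\substack{Q\in\QQ(\II),\ x\in Q\subset P(x)\\ \abs Q\varrho_\TT(x,\xi)\le1}}T_Q^{\xi_t}g(x).
\end{equation*}
The last sum runs over a terminal part of the chain $\{Q\in\QQ(\II):x\in Q\subset Q_t\}$, and this part shrinks as $\abs{\xi-\xi_t}$ grows.
By Lemma~\ref{L:jumps}, the sum is $O(V_t(x))$, and the cell splits into at most $2V_t(x)$ intervals on each of which the sum differs from a constant by $O(1)$.

Let $K\ge1$.
We use the first of these facts if $V_t(x)\le K$, and both of them otherwise.
This yields
\begin{equation*}
	F_x=O\bigl(H(x)+K\bigr)+\sum_\omega c_\omega\chi_\omega,
	\quad\text{where}\quad
	\sum_\omega\abs{c_\omega}^2\lesssim Y(x)=\sum_{t:\,V_t(x)>K}V_t(x)^3.
\end{equation*}
Here the $\omega$ are disjoint intervals, and both they and the numbers $c_\omega$ depend on $x$.
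The tail bound for $V_t$ gives $\int Y\lesssim2^{-K/2}N\log^4N$.

Let $\mathcal Vu(x)$ be the supremum of $(\sum_\omega\abs{\sum_{m\in\omega}u_me_m(x)}^2)^{1/2}$ over all families of disjoint intervals.
We have the Rademacher--Menshov bound $\nrm{\mathcal Vu}_2\lesssim\sqrt n\log(2n)$.
Indeed, once the spectrum of $u$ is enumerated increasingly, each interval splits into $O(\log(2n))$ dyadic blocks of indices, disjoint intervals use different blocks, and each index lies in $O(\log(2n))$ blocks.
Applying the Cauchy--Schwarz inequality twice in \eqref{E:shift-identity}, we obtain
\begin{equation*}
	\abs[\Big]{\int_0^1ugG_\II}\lesssim n(K+\log\log N)+2^{-K/4}\sqrt{nN}\log(2n)\log^2N.
\end{equation*}
It remains to choose $K$ so that $2^{K/4}=(2+N/n)\log(2n)\log^2N$.
\end{proof}

\paragraph{Local norms}

For the rest of this section, fix an integer $B\ge8$ and set $\theta=1/\log B<1/2$.
For an exponential sum $u=\sum u_\xi e_\xi$, write $\nrm u_{\ell^1}=\sum\abs{u_\xi}$.
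We define $\nrm g_I$ as the least constant such that
\begin{equation}\label{E:norm}
	\abs{\av{gu}_I}\le\nrm g_I\,\nrm u_{\ell^1}^{1-\theta}\nrm u_{2,I}^\theta
	\quad\text{for every exponential sum $u$.}
\end{equation}
It plays the role of the Marcinkiewicz norm $\ell^{2/\theta,\infty}$ of the Fourier coefficients of $g$ on $I$.
For every partition $\II$ of $J$, we have
\begin{equation}\label{E:monotone}
	\abs{\av g_J}\le\nrm g_J\le\max_{I\in\II}\nrm g_I\le\nrm g_\infty.
\end{equation}
The first inequality follows on taking $u=1$, the second from the concavity of $s\mapsto s^{\theta/2}$, and the third from $\nrm u_{2,I}\le\nrm u_{\ell^1}$.

\begin{lemma}\label{L:splitting}
If $\nrm g_I\le1$ and $s>0$, then there is $g_s\in L^2(I)$ with $\nrm{g_s}_{2,I}\le s^{1-\theta}$ and $\sup_\xi\abs{\av{(g-g_s)e_\xi}_I}\le s^{-\theta}$.
\end{lemma}

\begin{proof}
We have $\abs{\av{gu}_I}\le s^{-\theta}\nrm u_{\ell^1}+s^{1-\theta}\nrm u_{2,I}$.
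Consider the pairs $(u,v)$ of an exponential sum and a function in $L^2(I)$, normed by $s^{-\theta}\nrm u_{\ell^1}+s^{1-\theta}\nrm v_{2,I}$.
By the Hahn--Banach theorem, the functional $(u,u)\mapsto\av{gu}_I$ extends to all pairs with norm at most $1$.
On the pairs $(0,v)$, the extension has the form $\av{g_sv}_I$, and this $g_s$ has both properties.
\end{proof}

\begin{theorem}[multiplier theorem]\label{T:multiplier}
Let $\II$ be a partition of $J$ such that $\abs{G_\II}\le2B$.
Suppose that $\abs g\le(2B)^B$ and that $\nrm g_I\le1$ for every $I\in\II$.
Then $\nrm{gG_\II}_J\le K_0$, where $K_0=C\log^3B$ with an absolute constant $C\ge1$.
\end{theorem}

\begin{proof}
Let $J=[0,1)$.
We first show that
\begin{equation}\label{E:flat-test}
	\abs[\Big]{\int_0^1ugG_\II}\lesssim\theta^{-2}n^{1-\theta/2}
\end{equation}
for $u$ and $n$ as in Proposition~\ref{P:flat}.
If $n^{1/4}\ge(2B)^{B+1}$, this follows from $\nrm u_2\le\sqrt n$.
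We may therefore assume that $\log\log(16n)\lesssim\log B=1/\theta$.

Let $s_j=2^j\sqrt n/B$ for $j\ge0$, so that $s_j^{-\theta}=e\,2^{-j\theta}n^{-\theta/2}$.
Define $g_j$ on $J$ by applying Lemma~\ref{L:splitting} with $s=s_j$ on every $I\in\II$.
Since $uG_\II$ is an exponential sum on each $I$, the integral $\int u(g-g_j)G_\II$ tends to zero as $j\to\infty$.
By the Cauchy--Schwarz inequality,
\begin{equation*}
	\abs[\Big]{\int_0^1ug_0G_\II}\le2B\sqrt n\,s_0^{1-\theta}=2e\,n^{1-\theta/2}.
\end{equation*}
The function $\frac12s_j^\theta(g_{j+1}-g_j)$ is $(\II,4^{j+2}n)$-admissible, so Proposition~\ref{P:flat} gives
\begin{equation*}
	\abs[\Big]{\int_0^1u(g_{j+1}-g_j)G_\II}\lesssim2^{-j\theta}n^{1-\theta/2}(j+1/\theta).
\end{equation*}
Summing over $j$, we get \eqref{E:flat-test}.
Hence the $n$-th largest modulus of a Fourier coefficient of $gG_\II$ is $O(\theta^{-2}n^{-\theta/2})$.

Now let $u$ be any exponential sum with $\nrm u_{\ell^1}=1$, and put $\varepsilon=\nrm u_{2,J}\le1$.
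If $l$ is an integer nearest to $\xi$, then the $m$-th Fourier coefficient of $e_\xi$ on $[0,1)$ equals
\begin{equation*}
	\frac{e^{2\pi i\xi}-1}{2\pi i}\cdot\frac{\chi_{\{m\ne l\}}}{l-m}+O\Bigl(\frac1{1+(l-m)^2}\Bigr).
\end{equation*}
By the weak type $(1,1)$ of the discrete Hilbert transform and by Parseval's identity, the $n$-th largest modulus of a Fourier coefficient of $u$ is $O(\min\{n^{-1},\varepsilon n^{-1/2}\})$.
Consequently, splitting the sum at $n=\varepsilon^{-2}$, we find
\begin{equation*}
	\abs[\Big]{\int_0^1ugG_\II}\lesssim\theta^{-2}\sum_{n\ge1}n^{-\theta/2}\min\{n^{-1},\varepsilon n^{-1/2}\}\lesssim\theta^{-3}\varepsilon^\theta.\qedhere
\end{equation*}
\end{proof}

\begin{corollary}[products of blocks]\label{C:products}
Let $\II_0=\{[0,1)\},\II_1,\dots,\II_B$ be partitions of $[0,1)$, each refining the preceding one.
Suppose that $G_i=G_{\II_i}-G_{\II_{i-1}}$ satisfies $\abs{G_i}\le2$ for $1\le i\le B$, and write $G_\Omega=\sum_{i\in\Omega}G_i$.
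If $\Omega_1,\dots,\Omega_p\subset\{1,\dots,B\}$ are disjoint nonempty blocks of consecutive integers, then
\begin{equation*}
	\int_0^1\abs{G_{\Omega_1}\cdots G_{\Omega_p}}\le K_0^p.
\end{equation*}
\end{corollary}

\begin{proof}
List the blocks in increasing order, $\Omega_j=\{m_j+1,\dots,m_j'\}$.
Let $\abs g\le1$, and set $g_{p+1}=g$ and $g_j=g_{j+1}G_{\Omega_j}/K_0$.
All these functions are bounded by $(2B)^B$.
We claim that $\nrm{g_j}_J\le1$ for $J\in\II_{m_j}$.
Indeed, by downward induction and \eqref{E:monotone}, we have $\nrm{g_{j+1}}_I\le1$ for $I\in\II_{m_j'}$.
On $J$, the function $G_{\Omega_j}$ equals $G_\II$, where $\II$ consists of the members of $\II_{m_j'}$ inside $J$, so Theorem~\ref{T:multiplier} applies.
Finally, \eqref{E:monotone} gives $\abs{\int g_1}\le1$, and we take the supremum over $g$.
\end{proof}

\section{The Carleson Operator}\label{S:trig}

For an integer $d\ge1$, let $T^*f=\sup_{\xi\in\R}\abs{\sum_{\abs Q>2^{-d}}T_Q^\xi f}$.
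Our goal is the following estimate, which is uniform in~$d$.

\begin{theorem}[the dyadic model]\label{T:model}
If $f$ has height $D$, then $\nrm{T^*f}_1\lesssim De^{C\sqrt{\log D}}$.
\end{theorem}

\paragraph{Principal intervals}

We use the usual stopping intervals of a function $f$ of height $D$.
The interval $[0,1)$ is principal, with $\alpha_{[0,1)}=1$.
If $J$ is principal, let $\II_J$ consist of the maximal dyadic $I\subset J$ such that $\av{\abs f}_I>2\alpha_J$ or $\abs I=2^{-d}$.
Those $I\in\II_J$ with $\abs I>2^{-d}$ are declared principal, with $\alpha_I=\av{\abs f}_I$.
The families $\QQ(\II_J)$ partition $\{Q:\abs Q>2^{-d}\}$, and $\av{\abs f}_I\le4\alpha_J$ for $I\in\II_J$.
As $1\le\alpha_J\le2^D$, there are at most $D+1$ generations of principal intervals, whence
\begin{equation}\label{E:principal}
	\sum_J\alpha_J\abs J\le D+1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:model}]
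\emph{Step 1: reduction to few frequencies.}
By continuity in $\xi$ and monotone convergence, it suffices to estimate
\begin{equation}\label{E:linearized}
	\int_0^1a(x)\sum_{\abs Q>2^{-d}}T_Q^{\eta(x)}f(x)\dd x,
\end{equation}
where $\abs a\le1$ and $\eta$ takes finitely many values.
For each principal $J$, the function $f/(4\alpha_J)$ is $(\II_J,2^D)$-admissible.
Let $\TT_J$ and $H_J$ be given by Proposition~\ref{P:structure}, and let $\TT=\bigcup_J\TT_J$.
By \eqref{E:principal}, its counting function $\nu$ obeys $\int\nu\lesssim D^52^D\lesssim4^D$.

Let $t(x)$ be the first top attaining the minimum in $\varrho_\TT(x,\eta(x))$.
Let $P(x)$ be the largest dyadic interval containing $x$ with $\abs{P(x)}\varrho_\TT(x,\eta(x))\le1$, so that $P(x)\subset Q_{t(x)}$.
Fix a principal $J\ni x$.
Since $\varrho_{\TT_J}\ge\varrho_\TT$, the terms with $Q\in\QQ(\II_J)$ and $Q\not\subset P(x)$ contribute at most $4\alpha_JH_J(x)$.
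In the other terms with $Q\in\QQ(\II_J)$, we replace $\eta(x)$ by $\xi(x)=\xi_{t(x)}$, at cost $O(\alpha_J)$ by \eqref{E:bernstein}.
In view of \eqref{E:principal}, the integral \eqref{E:linearized} thus equals
\begin{equation*}
	\int_0^1fG+O(D\log D),\quad\text{where}\quad G=\sum_{\abs Q>2^{-d}}G_Q
\end{equation*}
and $G_Q$ is given by \eqref{E:GQ}.
Splitting the integral in \eqref{E:GQ} according to the value of $t(x)$, we write
\begin{equation*}
	G_Q=h_Q\sum_{t\in\TT}c_{Q,t}e_{\xi_t},\quad\text{where}\quad\sum_t\abs{c_{Q,t}}\le1.
\end{equation*}

\emph{Step 2: a crude bound.}
We claim that if $w\ge0$ has height $2D$ and $\abs{\varepsilon_Q}\le1$, then
\begin{equation}\label{E:crude}
	\int_0^1w\sum_{t\in\TT}\abs[\Big]{\sum_{\abs Q>2^{-d}}\varepsilon_Qc_{Q,t}h_Q}\lesssim D^2.
\end{equation}
For suitable functions $w_t$ with $\abs{w_t}=w$, the left-hand side equals $\sum_{t,Q}\varepsilon_Qc_{Q,t}\int w_th_Q$.
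This is at most
\begin{equation*}
	\int_0^1\abs[\Big]{\sum_{Q\subset P(x),\,\abs Q>2^{-d}}\varepsilon_Q\av{w_{t(x)}h_Q}_Qk_Q(x)}\dd x.
\end{equation*}
In this step, let $J$ run through the principal intervals of $w$.
Apply Lemma~\ref{L:jumps} to $w_t$ on each nonempty $Q_t\cap J$ at the level $4\alpha_J$.
By \eqref{E:union}, the last integral is at most a multiple of
\begin{equation*}
	\sum_J\alpha_J\abs J\log(2+\av\nu_J)\lesssim\sum_J\alpha_J\abs J\bigl(D+16^{-D}\av\nu_J\bigr)\lesssim D^2.
\end{equation*}
Here we used \eqref{E:principal} and $\sum_J\alpha_J\int_J\nu\le(2D+1)4^D\int\nu$.
This proves \eqref{E:crude}.

\emph{Step 3: reduction to few bounded terms.}
Let $b=2^j$ and $B=b^j$, where $j$ is the least integer for which $B\ge C_0D^4$, and $C_0$ is a large absolute constant.
Then $j\approx\sqrt{\log D}$.
For dyadic $I\subset J$, consider the vector
\begin{equation*}
	c(I,J)=\Bigl(\sum_{I\subsetneq Q\subset J}c_{Q,t}h_Q(y)\Bigr)_{t\in\TT}\in\ell^1(\TT),
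\end{equation*}
which does not depend on $y\in I$.
Set $\II_0=\{[0,1)\}$.
To obtain $\II_i$, split every $J\in\II_{i-1}$ into the maximal dyadic $I\subset J$ such that $\nrm{c(I,J)}_{\ell^1}\ge1$ or $\abs I=2^{-d}$.
These intervals satisfy $\nrm{c(I,J)}_{\ell^1}\le2$.
Hence the functions $G_i$ of Corollary~\ref{C:products} obey $\abs{G_i}\le2$.

Let $E$ be the union of the members of $\II_B$ that are longer than $2^{-d}$.
Outside $E$, we have $G=G_1+\dots+G_B$.
At a point of $E$, the $B$ successive vectors $c^1,\dots,c^B$ all have norm at least $1$.
Give the intervals in $\QQ(\II_i)\setminus\QQ(\II_{i-1})$ a common random sign $\varepsilon_Q$, independently for $i=1,\dots,B$, and put $\varepsilon_Q=0$ for all other $Q$.
By Khintchine's inequality, on $E$ we have
\begin{equation*}
	\mathbb E\sum_t\abs[\Big]{\sum_Q\varepsilon_Qc_{Q,t}h_Q}
	\gtrsim\sum_t\Bigl(\sum_i\abs{c^i_t}^2\Bigr)^{1/2}
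	\ge B^{-1/2}\sum_{i,t}\abs{c^i_t}\ge\sqrt B.
\end{equation*}
If $\abs E\ge4^{-D}$, then \eqref{E:crude} with $w=\chi_E/\abs E$ gives $\sqrt B\lesssim D^2$, which is false for large $C_0$.
Therefore $\abs E<4^{-D}$.

\emph{Step 4: counting.}
Divide $\{1,\dots,B\}$ into $b$ equal blocks, divide each of these in the same way, and so on.
This gives a $b$-ary tree of depth $j$.
Set $K=8(b+1)^4K_0$.
Call a block $\Omega$ \emph{heavy at $y$} if $\abs{G_{\Omega'}(y)}>K$ both for $\Omega'=\Omega$ and for all ancestors $\Omega'$ of $\Omega$.
Let $n_l$ be the number of heavy blocks of depth $l$.
Singletons are never heavy, so $n_j=0$.

If the root is heavy at $y$, choose the least $l$ maximizing $4^{-l}n_l$ and put $p(y)=n_l\ge1$.
Otherwise put $p(y)=0$.
If $p(y)=p\ge1$, then the heavy blocks of depth at most $l$ form a rooted subtree with at most $p(1+\frac14+\frac1{16}+\cdots)\le2p$ vertices.
Exactly $p$ of them lie at its deepest level.
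A depth-first traversal encodes such a subtree by a word of length $4p$ in $b+1$ letters, so there are at most $(b+1)^{4p}$ possibilities.
By Corollary~\ref{C:products}, applied to the $p$ deepest blocks, each of them occurs on a set of measure at most $(K_0/K)^p$.
Thus $\abs{\{y:p(y)=p\}}\le8^{-p}$, and the set $E'=\{y:p(y)>D\}$ has measure at most $4^{-D}$.

Outside $E'$, we have $n_l\le4^lD$ for all $l$, so there are at most $4^jD$ heavy blocks.
The maximal blocks that are not heavy partition $\{1,\dots,B\}$.
Each of them is the root or a child of a heavy block, and so satisfies $\abs{G_\Omega(y)}\le K$.
Consequently,
\begin{equation*}
	\abs G\le K(1+b4^jD)\lesssim De^{C\sqrt{\log D}}\quad\text{outside $E\cup E'$.}
\end{equation*}
Finally, \eqref{E:crude} with $w=\frac124^D\chi_{E\cup E'}$ gives $\int_{E\cup E'}\abs{fG}\lesssim2^{-D}D^2$.
As $\nrm f_1\le1$, the theorem follows.
\end{proof}

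\begin{corollary}\label{C:trig-height}
If $f$ has height $D$, then $\nrm{S^*f}_1\lesssim De^{C\sqrt{\log D}}$.
\end{corollary}

\begin{proof}
We average over dyadic grids as in \cite{Pet}.
Extend $f$ periodically, and let $\kappa(s)=\int k_{[0,1)}(v+s)h_{[0,1)}(v)\dd v$.
This function is odd, bounded by $1$ and supported in $[-1,1]$, and
\begin{equation*}
	\int_0^1\kappa=\int_0^1k_{[0,1)}(v)\min\{v,1-v\}\dd v=-\frac18.
\end{equation*}
Tile $\R$ by the intervals $[z+mr,z+(m+1)r)$, $m\in\mathbb Z$, and place an affine copy of the operator $\sum_{\abs Q>2^{-d}}T_Q^0$ on each tile.
Average over $z\in[0,r)$, and integrate over $r\in[\frac12,1]$ against $\mathrm dr/r$.
The result is the convolution with
\begin{equation*}
	\Phi_d(s)=\int_{2^{-d}}^1\kappa(s/\ell)\frac{\mathrm d\ell}{\ell^2}=\frac1s\int_{\abs s}^{2^d\abs s}\kappa.
\end{equation*}
At most three tiles meet $[0,1)$, and the average of $\abs f$ on each tile is at most $2$.
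Theorem~\ref{T:model} therefore gives
\begin{equation*}
	\int_0^1\sup_\xi\abs{\Phi_d*(fe_\xi)}\lesssim De^{C\sqrt{\log D}}.
\end{equation*}
The kernels $\Phi_d$ are supported in $[-1,1]$ and satisfy $\abs{\Phi_d(s)}\le1/\abs s$.
As $d\to\infty$, they converge there to $-1/(8s)+O(1)$.
Comparing with the Dirichlet kernel and using dominated convergence, we get
\begin{equation*}
	S_nf(x)=-\frac8\pi\lim_{d\to\infty}\int_\R f(x-s)\sin\bigl((2n+1)\pi s\bigr)\Phi_d(s)\dd s+O(1)
\end{equation*}
uniformly in $n$ and $x$.
Fatou's lemma completes the proof.
\end{proof}

\section{The Walsh--Carleson Operator}\label{S:walsh}

\paragraph{Walsh functions}

Let $w_n$ be the Walsh functions in Paley's order.
If $\abs Q=2^{-k}$, let $r_Q=w_{2^k}$, which is the Rademacher function equal to $h_Q$ on $Q$, and let $n_Q\in\{0,1\}$ be the binary digit of $n$ of weight $2^k$.
Paley's formula reads
\begin{equation}\label{E:paley}
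	W_nf=w_n\sum_Qn_Q\av{fw_nh_Q}_Qh_Q.
\end{equation}
We write $m\sim_Qn$ if $\lfloor m\abs Q\rfloor=\lfloor n\abs Q\rfloor$.
In that case $w_m=\pm w_n$ on $Q$, with a constant sign, and $m_P=n_P$ for all $P\subset Q$.
Otherwise, $w_m$ and $w_n$ are orthogonal on $Q$.

\begin{remark}
The multipliers $n_Q$ in \eqref{E:paley} depend on the frequency.
This rules out an identity like \eqref{E:shift-identity}, on which Section~\ref{S:multiplier} rests, and Proposition~\ref{P:example} below exploits exactly this dependence.
\end{remark}

\subsection{The upper bound}

\begin{theorem}\label{T:walsh-height}
If $f$ has height $D$, then $\nrm{W^*f}_1\lesssim D^{3/2}$.
\end{theorem}

After splitting $f$ into non-negative parts, adding constants and normalizing, we may assume that $\frac12\le f\le2^D$ and $\int f=1$.
By monotone convergence, we may consider only $n<2^d$, and hence only terms with $\abs Q>2^{-d}$.
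The dyadic maximal function of $f$ satisfies $\int Mf\lesssim D$.
We write $f(Q)=\int_Qf$ and, for a Walsh function $w$,
\begin{equation*}
	\beta_Q(w)=\abs{\av{fwh_Q}_Q}\big/\av f_Q\le1.
\end{equation*}

\paragraph{Groups attached to intervals}

We attach to each $Q$ with $\abs Q\ge2^{-d}$ a finite multiplicative group $\Gamma_Q$ of Walsh functions.
The interval $[0,1)$ \emph{inherits} the trivial group, and the children of $Q$ inherit the group generated by $\Gamma_Q$ and $r_Q$.
The group $\Gamma_Q$ is obtained from the inherited one by \emph{adjoining} finitely many generators, possibly none, according to some rule.
An interval $Q$ with $\abs Q>2^{-d}$ is called \emph{free} if $r_Q\notin\Gamma_Q$, and \emph{tied} otherwise.

\begin{lemma}\label{L:entropy}
For any rule, the following statements hold.
\begin{enumerate}
\item\label{en:entropy} One has $\sum_{Q\text{ free}}f(Q)\max_{w\in\Gamma_Q}\beta_Q(w)^2\le2D$.
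\item\label{en:tied} The number of tied intervals containing a point $x$ is at most the number of generators adjoined at intervals containing $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition every $Q$ of length $2^{-k}$ according to the values of the functions in $\Gamma_Q$, and let $f_k$ be the conditional expectation of $f$ with respect to the resulting partition of $[0,1)$.
These partitions become finer as $k$ grows.
Let $Q$ be free, $\abs Q=2^{-k}$ and $w\in\Gamma_Q$.
The function $f_kw\chi_Q$ lies in the linear span of $\Gamma_Q$, so it is orthogonal to $r_Q$.
Hence $f(Q)\beta_Q(w)=\abs{\int(f_{k+1}-f_k)wh_Q}$, and Pinsker's inequality gives
\begin{equation*}
	f(Q)\beta_Q(w)^2\le\frac1{f(Q)}\Bigl(\int_Q\abs{f_{k+1}-f_k}\Bigr)^2\le2\int_Q(f_{k+1}\log f_{k+1}-f_k\log f_k).
\end{equation*}
The last integral is non-negative for every $Q$, free or tied.
The sum of these integrals telescopes and is at most $\int f\log f\le D$, which proves \ref{en:entropy}.

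For \ref{en:tied}, consider the group inherited by the interval of length $2^{-d}$ containing $x$.
It contains $d$ distinct Rademacher functions, so it needs at least $d$ generators.
It is generated by the functions adjoined along the way together with the $r_Q$ for free $Q\ni x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:walsh-height}]
\emph{Step 1: reduction to few frequencies.}
Let $\lambda\in\{1,\frac12,\frac14,\dots\}$.
Go through the intervals with $\abs Q\ge2^{-d}$ in order of decreasing length.
Select a pair $(Q,n)$ if $\abs{\av{fw_n}_Q}>\lambda$ and $n\not\sim_Qn_t$ for all previously selected pairs $t=(Q_t,n_t)$ with $Q_t\supset Q$.
Call the resulting family $\TT_\lambda$.
The functions $w_{n_t}\chi_{Q_t}$ are orthogonal, so $\sum_{t\in\TT_\lambda}\abs{Q_t}\le2^D\lambda^{-2}$.

Fix $x$ and $n$, and let $Q_i\ni x$ have length $2^{-i}$.
Set $s_i=\max\{\abs{\av{fw_m}_{Q_j}}:j\le i,\ m\sim_{Q_i}n\}$.
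If $s_i>\lambda$, then some $t\in\TT_\lambda$ satisfies $Q_i\subset Q_t$ and $n\sim_{Q_i}n_t$.
For $\lambda<1$, consider the terms of \eqref{E:paley} with $\lambda<s_{i+1}\le2\lambda$.
The first has modulus at most $4\lambda$.
In the others, we may replace $n$ by a single $n_t$, up to a common sign.
As in Proposition~\ref{P:structure}, their sum is $O(\lambda V_{\lambda,t}(x))$, where $V_{\lambda,t}$ comes from Lemma~\ref{L:jumps} for $fw_{n_t}$ at the level $2\lambda$, with $\varepsilon_Q=(n_t)_Q$.
The first term with $s_{i+1}>1$ is at most $Mf(x)$, and in the later ones we may replace $n$ by a single $n_t$ with $t\in\TT_1$.
Using \eqref{E:union}, we conclude that it suffices to bound $\int\max_{t\in\TT_1}Z_t$, up to an error $O(D)$, where
\begin{equation*}
	Z_t(x)=\max_\CC\abs[\Big]{\sum_{Q\in\CC}(n_t)_Q\av{fw_{n_t}h_Q}_Qh_Q(x)}
\end{equation*}
and $\CC$ runs through the chains at $x$ inside $Q_t$.

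\emph{Step 2: terms with $\beta_Q(w_{n_t})>D^{-1/2}$.}
Given $\beta\in(0,1]$, use the following rule.
Suppose that the group $\Gamma$ inherited by $Q$ does not contain $r_Q$, and that some $w$ satisfies $\beta_Q(w)>\beta$ and $wr_Q\notin\Gamma$.
Then adjoin one such $w$ and \emph{mark} $Q$.
Otherwise adjoin nothing.
Marked intervals are free.
By both parts of Lemma~\ref{L:entropy}, the sum of $f(Q)$ over all marked and all tied intervals is at most $4D\beta^{-2}$.

If $Q$ is free and unmarked, and $\beta_Q(w)>\beta$, then $wr_Q\in\Gamma_Q$.
So $w\notin\Gamma_Q$, while $w\in\Gamma_P$ for all $P\subsetneq Q$.
For given $x$ and $w$, this happens for at most one $Q\ni x$.
Therefore
\begin{equation*}
	\int_0^1\sup_w\sum_{Q\ni x:\,\beta_Q(w)>\beta}\av f_Q\dd x\le4D\beta^{-2}+\int_0^1Mf\lesssim D\beta^{-2}.
\end{equation*}
Multiply by $2\beta$ and sum over $\beta=2^iD^{-1/2}\le1$, $i\ge0$.
We see that the terms in question contribute $O(D^{3/2})$, even in absolute value.

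\emph{Step 3: the square function of the other terms.}
Put $\beta_{Q,t}=\beta_Q(w_{n_t})$ if $Q\subset Q_t$ and this number is at most $D^{-1/2}$, and $\beta_{Q,t}=0$ otherwise.
Define
\begin{equation*}
	\sigma_t=\Bigl(\sum_Q\beta_{Q,t}^2\av f_Q^2\chi_Q\Bigr)^{1/2}
	\quad\text{and}\quad
	\sigma=\max_{t\in\TT_1}\sigma_t.
\end{equation*}
We claim that $\int\sigma\lesssim D$.
Partition $\{\sigma>0\}$ into sets $E_t\subset Q_t$ on which $\sigma=\sigma_t$.
Set $\mu_{Q,t}=\abs{Q\cap E_t}/\abs Q$ for $Q\subset Q_t$, and $\mu_{Q,t}=0$ otherwise.
By the Cauchy--Schwarz inequality,
\begin{equation*}
	\Bigl(\int\sigma\Bigr)^2\le\int Mf\int\frac{\sigma^2}{Mf}\lesssim D\,\Sigma,
	\quad\text{where}\quad
	\Sigma=\sum_Qf(Q)\sum_t\mu_{Q,t}\beta_{Q,t}^2.
\end{equation*}

To estimate $\Sigma$, we use a random rule.
Let $U_t$ be independent and uniform on $[0,1]$.
At $Q$, adjoin every $w_{n_t}$ with $U_t<\mu_{Q,t}/2$ that is not already in the inherited group.
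Let $Y_Q$ be the largest $\beta_{Q,t}^2$ among those $t$ with $U_t<\mu_{Q,t}/2$, or zero if there are none.
Since $\sum_t\mu_{Q,t}\le1$, a given $t$ is the only such index with probability at least $\mu_{Q,t}/4$.
Hence $\Sigma\le4\,\mathbb E\sum_Qf(Q)Y_Q$.
Apply Lemma~\ref{L:entropy}\,\ref{en:entropy} to the free intervals, and Lemma~\ref{L:entropy}\,\ref{en:tied} with $Y_Q\le1/D$ to the tied ones.
This gives
\begin{equation*}
	\Sigma\lesssim D+\frac1D\sum_t\int f\max_Q(\mu_{Q,t}\chi_Q)\le D+\frac1D\sum_t\int_{Q_t}f\,M\chi_{E_t}.
\end{equation*}
The dyadic Fefferman--Stein inequality states that $\int_{\{M\chi_E>s\}}f\le s^{-1}\int_EMf$.
Integrating it over $s\in(4^{-D},1)$, we obtain
\begin{equation*}
	\sum_t\int_{Q_t}f\,M\chi_{E_t}\le4^{-D}\sum_tf(Q_t)+D\log4\int Mf\lesssim D^2.
\end{equation*}
Thus $\Sigma\lesssim D$, which proves the claim.

\emph{Step 4: conclusion.}
Define $Z_t'$ as $Z_t$, omitting the terms treated in Step~2.
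It is at most twice the maximal function of a real Haar series whose square function is at most $\sigma_t$.
The exponential inequality for dyadic martingales \cite{CWW} states that
\begin{equation*}
	\abs{\{Z_t'>2Ks,\ \sigma_t\le s\}}\le2e^{-K^2/2}\abs{Q_t}\quad\text{for $K,s>0$.}
\end{equation*}
For $K\ge1$, Kolmogorov's inequality also gives $\abs{\{Z_t'>2Ks\}}\le4^Ds^{-2}\abs{Q_t}$.
Therefore
\begin{equation*}
	\abs{\{\max_tZ_t'>2Ks\}}\le\abs{\{\sigma>s\}}+2\cdot8^D\min\{e^{-K^2/2},s^{-2}\}.
\end{equation*}
Take $K=3\sqrt D$ and integrate over $s>0$.
We get $\int\max_tZ_t'\lesssim\sqrt D\,(1+\int\sigma)\lesssim D^{3/2}$.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{P:example}
For every integer $D\ge1$, there is $f\ge0$ such that $\int f=1$, $\int f^2\le16^D$ and $\nrm{W^*f}_1\ge\frac14D^{3/2}$.
\end{proposition}

\begin{proof}
Label the first $D(D+2)$ Rademacher functions, in their natural order, as
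\begin{equation*}
	r_{1,1},\dots,r_{1,D},s_1,\quad r_{2,1},\dots,r_{2,D},s_2,\quad\dots,\quad r_{D,1},\dots,r_{D,D},s_D,\quad\rho_1,\dots,\rho_D.
\end{equation*}
Set
\begin{equation*}
	\phi=\prod_{j=1}^D\Bigl((1+s_j)\prod_{i=1}^D(1+D^{-1/2}r_{j,i})\Bigr),
	\qquad v_i=\rho_i\prod_{j=1}^Dr_{j,i},
	\qquad f=\phi\prod_{i=1}^D(1+v_i).
\end{equation*}
All the factors are independent, so $\int f=1$ and $\int f^2=4^D(1+1/D)^{D^2}\le16^D$.

Let $\phi_{j,i}$ be the product of those factors of $\phi$ whose Rademacher functions precede $r_{j,i}$.
The martingale difference of $f$ corresponding to $r_{j,i}$ is $D^{-1/2}\phi_{j,i}r_{j,i}$.
Let $X_i$ be the sum of these differences over $j$.
Given $A\subset\{1,\dots,D\}$, choose $n$ with $w_n=\prod_{i\in A}v_i$.
Then $fw_n=f$.
On $\{\phi=0\}$, the differences corresponding to the $\rho_i$ vanish, so \eqref{E:paley} gives $\abs{W_nf}=\abs{\sum_{i\in A}X_i}$ there.
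Choosing $A$ according to the signs of the $X_i$, we get $W^*f\ge\frac12\sum_i\abs{X_i}$ on $\{\phi=0\}$.

This set contains the disjoint sets $E_j=\{s_1=\dots=s_{j-1}=1,\ s_j=-1\}$.
On $E_j$, only the first $j$ terms of $X_i$ survive.
Neither $E_j$ nor the first $j-1$ terms depend on $r_{j,i}$, whence
\begin{equation*}
	\int_{E_j}\abs{X_i}\ge D^{-1/2}\int_{E_j}\phi_{j,i}=\tfrac12D^{-1/2}.
\end{equation*}
Summation over $i$ and $j$ completes the proof.
\end{proof}

\section{Optimal Spaces and Sharp Constants}\label{S:optimal}

It remains to pass from functions of a given height to Orlicz and Lebesgue spaces.
We write $p'=p/(p-1)$.

\begin{lemma}[extrapolation]\label{L:extrapolation}
Let $U$ be $S^*$ or $W^*$, and let $\Lambda\colon[1,\infty)\to[1,\infty)$ be non-decreasing with $\Lambda(2s)\lesssim\Lambda(s)$.
Suppose that $\nrm{Uf}_1\lesssim\Lambda(D)$ for every $f$ of height $D$.
Then
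\begin{equation}\label{E:modular}
	\nrm{Uf}_1\lesssim1+\int_0^1\abs f\,\Lambda\bigl(\log(e+\abs f)\bigr)\quad\text{for $f\in L^1$,}
\end{equation}
and $\nrm U_{L^p\to L^p}\lesssim\Lambda(p')$ for $p\in(1,\frac43]$.
The constants depend only on $\Lambda$ and on those in the hypotheses.
\end{lemma}

\begin{proof}
For $k\ge2$, let $f_k=f\chi_{\{2^{k-1}<\abs f\le2^k\}}$ and $b_k=\nrm{f_k}_1+2^{-k}$.
Then $f_k/b_k$ has height $2k$, and $\frac12f\chi_{\{\abs f\le2\}}$ has height $4$.
Summing the corresponding estimates, we get \eqref{E:modular}.
Since $\Lambda(s)\lesssim\Lambda(p')e^{s/p'}$ and $1+1/p'\le p$, it follows by homogeneity that
\begin{equation}\label{E:Lp-L1}
	\nrm{Uf}_1\lesssim\Lambda(p')\nrm f_p\quad\text{for $p\in(1,2]$.}
\end{equation}

Next, we use random translations in the circle group or in the dyadic group.
Let $\abs E>0$ and $m=\lfloor1/\abs E\rfloor$.
Put $F=\sum_{i\le m}\varepsilon_if(\cdot+z_i)$, with independent random signs $\varepsilon_i$ and independent uniform points $z_i$.
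As $p\le2$, we have $\mathbb E\nrm F_p\le m^{1/p}\nrm f_p$.
The average of $UF(x)$ over the signs is at least $\max_iUf(x+z_i)$.
Keeping only the event that exactly one point $x+z_i$ lies in $E$, we obtain
\begin{equation*}
	\mathbb E\nrm{UF}_1\ge m(1-\abs E)^{m-1}\int_EUf\ge\frac me\int_EUf.
\end{equation*}
By \eqref{E:Lp-L1}, therefore, $\int_EUf\lesssim\Lambda(p')\abs E^{1/p'}\nrm f_p$.
Let $U'$ be the adjoint of a linearization of $U$ that uses finitely many partial sums.
We have shown that
\begin{equation}\label{E:restricted}
	\nrm{U'a}_q\lesssim\Lambda(q)\abs E^{1/q}\quad\text{whenever $\abs a\le\chi_E$ and $q\ge2$.}
\end{equation}

Finally, let $q\ge4$ and let $a$ be simple.
Set $E_k=\{2^{k-1}<\abs a\le2^k\}$ and $\gamma_k=2^{kq}\abs{E_k}$ for $k\in\mathbb Z$.
By \eqref{E:restricted}, there is $K\approx\Lambda(q)$ such that
\begin{equation*}
	\nrm{U'(a\chi_{E_k})}_{q/2}\le K2^{-k}\gamma_k^{2/q}
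	\quad\text{and}\quad
	\nrm{U'(a\chi_{E_k})}_{2q}\le K2^{k/2}\gamma_k^{1/(2q)}.
\end{equation*}
Sum the first estimate over $k>j$ and the second over $k\le j$.
The inequalities of Jensen and Chebyshev then give
\begin{equation*}
	2^{jq}\abs{\{\abs{U'a}>5K2^j\}}\le\sum_k2^{-\abs{k-j}/2}\gamma_k.
\end{equation*}
Summing over $j$ and taking the $q$-th root, we get $\nrm{U'a}_q\lesssim\Lambda(q)\nrm a_q$.
The assertion follows by duality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:trig}]
Estimate \eqref{E:trig-orlicz}, and the upper bound in \eqref{E:trig-Lp} for $p\le\frac43$, follow from Corollary~\ref{C:trig-height} and Lemma~\ref{L:extrapolation} with $\Lambda(s)=se^{C\sqrt{\log s}}$.
The range $\frac43\le p\le2$ is covered by the Carleson--Hunt theorem.

The Abel means of a Fourier series are averages of its partial sums.
So, for $f\ge0$, the function $S^*f$ dominates a multiple of the Hardy--Littlewood maximal function of $f$.
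The norm of the latter operator on $L^p$ is comparable to $p'$.
Moreover, by Stein's theorem~\cite{Ste}, the maximal function is integrable only if $f\in L\log L$.
This gives both lower bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:walsh}]
The upper bounds follow from Theorem~\ref{T:walsh-height} and Lemma~\ref{L:extrapolation} with $\Lambda(s)=s^{3/2}$, together with Sj\"olin's theorem~\cite{Sjo} for $\frac43\le p\le2$.

Let $f$ be as in Proposition~\ref{P:example}.
Since $\int f^2\le16^D$, estimate \eqref{E:modular} gives $\nrm{W^*(f\chi_{\{f>32^D\}})}_1\lesssim1$.
Hence, for every $k\ge1$, there is a function $g_k$ with
\begin{equation*}
	\nrm{g_k}_1\le1,\qquad\abs{g_k}\le2^{k/2}\qquad\text{and}\qquad\nrm{W^*g_k}_1\gtrsim k^{3/2}.
\end{equation*}
Indeed, take $f\chi_{\{f\le32^D\}}$ with $D=\lfloor k/10\rfloor$ if $k$ is large, and the constant $1$ otherwise.
For $k=\lceil p'\rceil$, we have $\nrm{g_k}_p\le2$, which proves the lower bound for the norm on $L^p$.

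Now suppose that $W^*\colon X\to L^1$, and let $g\in X$ with $\nrm g_1\le1$.
Set $b_k=\int_{\{2^k<\abs g\le2^{k+1}\}}\abs g$ for $k\ge1$, and choose disjoint dyadic intervals $J_k$ with $\abs{J_k}\approx k^{-2}$.
Let $F$ equal the affine copy of $b_k\abs{J_k}^{-1}g_k$ on each $J_k$, and zero elsewhere.
Then $\int_{J_k}\abs F\le b_k$, and $\abs F\le C2^k$ on $J_k$ for some $C\ge1$.
Consequently,
\begin{equation*}
	\int_0^1(\abs F/C-s)_+\le\sum_{k:\,2^k>s}b_k\le\int_0^1(2\abs g-s)_+\quad\text{for $s>0$.}
\end{equation*}
This is equivalent to $\int_0^\tau F^*\le2C\int_0^\tau g^*$ for all $\tau\in(0,1)$, where $F^*$ and $g^*$ are the non-increasing rearrangements.
By the Hardy--Littlewood--P\'olya principle \cite[Chapter~2, Theorem~4.6]{BS}, we get $F\in X$.

By \eqref{E:paley}, the restriction of $W_{n/\abs{J_k}}F$ to $J_k$ is the affine copy of $b_k\abs{J_k}^{-1}W_ng_k$.
Therefore
\begin{equation*}
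	\sum_{k\ge1}k^{3/2}b_k\lesssim\nrm{W^*F}_1<\infty,
\end{equation*}
that is, $g\in L(\log L)^{3/2}$.
Conversely, an inclusion between r.i.\ spaces is always continuous, so every r.i.\ space contained in $L(\log L)^{3/2}$ is mapped into $L^1$.
\end{proof}

\end{document}
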